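\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Rotating Navier--Stokes equations in cylinders]
{Global solutions to the rotating Navier--Stokes equations in cylinders of arbitrary cross-section}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes equations, Coriolis force, slip boundary condition, global regularity, resonances, helicity}
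\subjclass[2020]{35Q30, 76D03, 76U05}

\begin{abstract}
We study the 3D Navier--Stokes equations with the Coriolis force in a bounded upright cylinder with slip walls. The height and the smooth cross-section are arbitrary. We prove that large initial data in $H^1$ and large external forces generate a unique global strong solution once the rotation is fast enough, with a threshold determined by their norms. No non-resonance condition is imposed. We also prove that the resonant limit system is globally solvable and describes the flow. The proof does not count resonances. It rests on an exact conservation law, which shows that inertial waves of opposite helicity travel in opposite vertical directions.
\end{abstract}
\maketitle

\section{Introduction}
We study the Navier--Stokes equations with the Coriolis force in the cylinder $D=\Sigma\times(0,h)$:
\begin{equation}\label{NS}
\begin{cases}
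\partial_tu-\nu\Delta u+\Omega e_3\times u+u\cdot\nabla u+\nabla p=f,\quad \dv u=0 & t>0,\ x\in D,\\
u\cdot n=0,\quad [2\mathbb{D}(u)n+\gamma u]_{\tan}=0 & t>0,\ x\in\partial\Sigma\times(0,h),\\
u_3=\partial_3u_1=\partial_3u_2=0 & t>0,\ x\in\Sigma\times\{0,h\},\\
u(0,x)=u_0(x) & x\in D.
\end{cases}
\end{equation}
Here $\Sigma\subset\mathbb{R}^2$ is a bounded domain with smooth boundary, not necessarily simply connected, and $h>0$. The unknowns are the velocity $u$ and the pressure $p$, while the initial velocity $u_0$ and the force $f$ are given. We write $n$ for the outer normal and $\mathbb{D}(u)$ for the symmetric part of $\nabla u$. The constants $\nu>0$, $\Omega\in\mathbb{R}$ and $\gamma\ge0$ are the viscosity, the Coriolis parameter and the friction coefficient of the side wall. If $\gamma=0$, the whole boundary is stress-free.

Our aim is to show that fast rotation yields the global regularity for \eqref{NS} with large data, for every $\Sigma$ and every $h$.

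Let us review what is known. In $\mathbb{R}^3$ the inertial waves generated by the Coriolis force disperse, and the global regularity for large $|\Omega|$ follows from Strichartz estimates; see Chemin--Desjardins--Gallagher--Grenier \cite{CDGG}. Iwabuchi--Takada \cite{IT} and Koh--Lee--Takada \cite{KLT} obtained explicit thresholds. Gallay--Roussier-Michon \cite{GRM} treated an infinite layer, and Feng--Wang--Wu \cite{FWW} recently treated fractional horizontal dissipation.

In a periodic box the waves do not disperse. Their resonant interactions survive as $|\Omega|\to\infty$, and the limit system is three-dimensional. Babin--Mahalov--Nicolaenko \cite{BMN1,BMN2} proved the global regularity, first for generic periods and then for all periods. For the latter they used the explicit dispersion relation to show that resonant triads are sparse, so that the limit system obeys estimates of two-dimensional type. This counting argument was refined by Kishimoto--Yoneda \cite{KY} and extended to near resonances by Cheng--Sakellaris \cite{ChS}.

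We next turn to cylinders. The result closest to ours is that of Mahalov--Nicolaenko \cite{MN}, who obtained the global regularity in circular cylinders, where the waves are given by Bessel functions. For the Euler equations in the same geometry, Mahalov--Nicolaenko--Bardos--Golse \cite{MNBG} proved the long-time solvability for generic heights. Golse--Mahalov--Nicolaenko \cite{GMN} showed that there are resonant heights at which the enstrophy of the limit system has large bursts. For more general cross-sections, Bresch--Desjardins--G\'erard-Varet \cite{BDG} studied the limit of weak solutions with turbulent viscosity, under a geometric assumption and a genericity assumption. Strong solutions in cylinders were constructed by Zaj\k{a}czkowski \cite{Z} and Paicu--Raugel \cite{PR}, but their large-time results need smallness conditions. To our knowledge, the global regularity for large data in a rapidly rotating cylinder of general cross-section has remained open.

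Let $V(D)$ be the space of divergence-free fields in $H^1(D)$ tangent to $\partial D$. If $\gamma=0$ and $\Sigma$ is a disc or a concentric annulus, we denote by $\K$ the one-dimensional space of rigid rotations about the axis of $D$. Otherwise we put $\K=\{0\}$. Our main theorem is the following.

\begin{thm}\label{thm1}
For every $M>0$ there exists $\Omega_0=\Omega_0(\Sigma,h,\nu,\gamma,M)>0$ with the following property. Let $u_0\in V(D)$, let $f(t)$ be orthogonal to $\K$ in $L^2(D)$ for a.e.\ $t$, and assume
\begin{equation}\label{size}
\|u_0\|_{H^1(D)}+\sup_{t\ge0}\|f\|_{L^2(t,t+1;L^2(D))}\le M,\qquad |\Omega|\ge\Omega_0.
\end{equation}
Then \eqref{NS} has a unique global solution in the class
\begin{equation*}
u\in C([0,\infty);V(D))\cap L^2_{\rm loc}([0,\infty);H^2(D)).
\end{equation*}
Moreover, $\|u(t)\|_{L^2}+\|\partial_3u(t)\|_{L^2}$ is bounded by a constant depending only on $\Sigma,h,\nu,\gamma$ and $M$.
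\end{thm}

\begin{rem}\noindent
\begin{itemize}
\item[(i)] No pair $(\Sigma,h)$ is excluded, and the data need not be well-prepared. The force may depend on $\Omega$ and may oscillate in resonance with the waves.
\item[(ii)] The condition $f\perp\K$ only serves to keep the energy bounded. It is not needed on finite time intervals (Proposition \ref{finite}).
\item[(iii)] The threshold $\Omega_0$ is obtained by compactness and is not explicit. The proof uses that the side wall is vertical and that the lids are stress-free.
\end{itemize}
\end{rem}

Next we describe the limit $|\Omega|\to\infty$. Extend $u_1,u_2$ evenly and $u_3$ oddly in $x_3$, and likewise $f$. Then \eqref{NS} becomes a special case of the problem in $Q=\Sigma\times\T$, $\T=\mathbb{R}/2h\mathbb{Z}$, with the side wall condition only. We work in $Q$ from now on. Put
\[
H:=\{u\in L^2(Q)^3\ ;\ \dv u=0,\ u\cdot n=0\text{ on }\partial Q\},\qquad V:=H\cap H^1(Q)^3.
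\]
Let $\mathbb{P}$ be the orthogonal projection onto $H$, let $E_0$ be the vertical average, and define
\begin{gather*}
Su:=\mathbb{P}(e_3\times u),\qquad W:=\{v\in V\ ;\ \curl(v-E_0v)\cdot n=0\text{ on }\partial Q\},\\
a(u,v):=2\int_Q\mathbb{D}(u):\mathbb{D}(v)+\gamma\int_{\partial Q}u\cdot v,\qquad
b(u,v,w):=\int_Q(u\cdot\nabla v)\cdot w.
\end{gather*}
The operator $S$ is bounded and skew-adjoint on $H$. We write
\[
v^\tau:=e^{-\tau S}v,\qquad \langle F\rangle:=\lim_{L\to\infty}\frac1L\int_0^LF(\tau)\,d\tau .
\]
We shall see that $\bar a(u,v):=\langle a(u^\tau,v^\tau)\rangle$ and $\bar b(u,v,w):=\langle b(u^\tau,v^\tau,w^\tau)\rangle$ are bounded forms on $W$. The resonant system is
\begin{equation}\label{RES}
\frac{d}{dt}(v,\phi)+\nu\bar a(v,\phi)+\bar b(v,v,\phi)=(E_0f,\phi)\quad\text{for all }\phi\in W,\qquad v(0)=u_0.
\end{equation}

\begin{thm}\label{thm2}
Let $T>0$, $u_0\in V$ and $f\in L^2(0,T;H)$. Then \eqref{RES} has a unique solution $v\in C([0,T];H)$ such that
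\begin{equation}\label{class}
v,\ \partial_3v\in L^\infty(0,T;H)\cap L^2(0,T;W).
\end{equation}
For large $|\Omega|$ the strong solution $u^\Omega$ in $Q$ exists on $[0,T]$, and
\[
\lim_{|\Omega|\to\infty}\ \sup_{0\le t\le T}\|u^\Omega(t)-e^{-\Omega tS}v(t)\|_{L^2}=0 .
\]
The average $E_0v$ solves the two-dimensional, three-component Navier--Stokes equations in $\Sigma$ with the slip condition and the force $E_0f$.
\end{thm}

For a general $\Sigma$ the frequencies of the waves are not explicit, and the product of two modes is spread over infinitely many modes. Thus the counting argument of \cite{BMN2} is not available. We replace it by an argument in the physical space.

The waves are eigenfields of a self-adjoint realization $R$ of the curl, and we call the sign of the eigenvalue the helicity. We estimate $\||R|^{1/2}w\|_{L^2}$ for the wave part $w$ of the resonant system. In this estimate the interactions of three waves with the same helicity cancel, as in Biferale--Titi \cite{BT} and Lei--Lin--Zhou \cite{LLZ}. Every remaining term contains two waves of opposite helicity. It is known in the physical literature that such waves carry energy in opposite vertical directions (see \cite{Dav}). Our key step is an exact form of this principle: a linear wave of helicity $\pm$ satisfies
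\begin{equation}\label{key}
\partial_\tau\int_0^\infty\!\!\int_\Sigma|e^{-s|R|}w^\tau|^2\,dx_h\,ds=\pm\,\partial_3\int_\Sigma|(R^{-1}w^\tau)_3|^2\,dx_h .
\end{equation}
The extra variable $s$, in the spirit of the extension method \cite{CS}, makes both integrals nonnegative. We combine \eqref{key} with a one-dimensional interaction identity, which is a version of the div-curl lemma of Wang--Zhou \cite{WZ} (see also \cite{PV}). This gives a bilinear estimate that costs one derivative, as in two dimensions, instead of the $3/2$ derivatives of the Sobolev inequality.

To return to \eqref{NS}, we filter the solution by $e^{\Omega tS}$ as in \cite{Sch,CDGG} and compare it with a Galerkin solution of the resonant system by the energy method. Because of the wall, the usual $H^1$ energy estimate is not uniform in $\Omega$. We therefore use only vertical derivatives, as in the anisotropic theory \cite{CDGG,PR}.

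Theorem \ref{thm1} has the following application. By a Leray--Hopf solution we mean a weak solution which satisfies the energy inequality from $t=0$ and from almost every later time.

\begin{cor}\label{cor}
Assume $\K=\{0\}$ and $\sup_{t\ge0}\|f\|_{L^2(t,t+1;L^2(D))}\le M$. There exists $\Omega_1=\Omega_1(\Sigma,h,\nu,\gamma,M)$ such that, for $|\Omega|\ge\Omega_1$, every Leray--Hopf solution of \eqref{NS} is a strong solution after a finite time, whatever its initial energy.
\end{cor}

Section 2 collects the basic estimates and the spectral theory of $S$. Section 3 contains the bilinear estimate for linear waves, which we apply to the resonant system in Section 4. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section 5, and Theorem \ref{thm2} in Section 6.

After rescaling, we may and do assume $\nu=1$ and $h=\pi$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(Q)$, and $x_h=(x_1,x_2)$, $w_h=(w_1,w_2)$. Positive constants $C$ and $c$ may change from line to line. They never depend on $\Omega$ unless this is indicated.

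\section{Preliminaries}
We recall three classical facts: the Korn inequality, the regularity for the Stokes problem with the slip condition \cite{SS,BdV}, and the regularity for the div-curl system \cite{Schw}. Their proofs are local and apply to $Q$.

\begin{lemm}\label{classical}\noindent
\begin{itemize}
\item[(1)] $a(u,u)+\|u\|^2$ is equivalent to $\|u\|_{H^1}^2$ on $V$.
\item[(2)] The self-adjoint operator $A$ on $H$ associated with $a$ is $-\mathbb{P}\Delta$, defined on the fields in $V\cap H^2$ which satisfy the slip condition. It obeys $\|u\|_{H^2}\le C(\|Au\|+\|u\|)$.
\item[(3)] If $u\in H$ and $\curl u\in H^m$ with $m\ge0$, then $\|u\|_{H^{m+1}}\le C_m(\|\curl u\|_{H^m}+\|u\|)$. A planar field $y$ tangent to $\partial\Sigma$ satisfies
\[
\|y\|_{H^1(\Sigma)}\le C\big(\|\dv_hy\|_{L^2(\Sigma)}+\|\curl_hy\|_{L^2(\Sigma)}+\|y\|_{L^2(\Sigma)}\big).
\]
\end{itemize}
\end{lemm}

Replacing $f$ by $\mathbb{P}f$, we write the problem in $Q$ as
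\begin{equation}\label{abs}
\partial_tu+Au+\Omega Su+\mathbb{P}(u\cdot\nabla u)=f,\qquad u(0)=u_0 .
\end{equation}
We use the spaces
\[
X:=L^\infty(\T;L^4(\Sigma)),\qquad Y:=L^2(\T;L^4(\Sigma)).
\]
The Ladyzhenskaya inequality in $\Sigma$ and the trace embedding $H^1(Q)\to H^{1/2}(\Sigma)\subset L^4(\Sigma)$ give
\begin{equation}\label{XY}
\|g\|_Y^2\le C\|g\|\|g\|_{H^1},\qquad \|g\|_X\le C\|g\|_{H^1}.
\end{equation}
For $u,v,w\in V$ we have
\begin{equation}\label{b}
b(u,v,w)=-b(u,w,v),\qquad |b(u,v,w)|\le\|u\|_Y\|\nabla v\|\|w\|_X .
\end{equation}

\begin{lemm}\label{aniso}
For $g,g'\in H^1(Q)$ and $0<\ell\le1$,
\[
\|g\|_X\le\|g'\|_X+\ell^{-1/2}\|g-g'\|_Y+\ell^{1/2}\|\partial_3g\|_Y .
\]
\end{lemm}
\begin{proof}
Put $mg:=\ell^{-1}\int_0^\ell g(x_h,x_3+s)\,ds$. By the Minkowski and Cauchy--Schwarz inequalities,
\[
\|mg\|_X\le\min\{\|g\|_X,\ell^{-1/2}\|g\|_Y\},\qquad \|g-mg\|_X\le\ell^{1/2}\|\partial_3g\|_Y .
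\]
Now write $g=mg'+m(g-g')+(g-mg)$.
\end{proof}

\begin{lemm}\label{local}
Let $u_0\in V$ and $f\in L^2_{\rm loc}([0,\infty);H)$. Then \eqref{abs} has a unique maximal solution $u\in C([0,T^*);V)\cap L^2_{\rm loc}([0,T^*);D(A))$. Put
\[
\G(t):=\int_0^t\|u(s)\|_X^4\,ds .
\]
If $T^*<\infty$, then $\G(t)\to\infty$ as $t\to T^*$. Moreover, for $t<T^*$,
\begin{equation}\label{vert}
\sup_{[0,t]}\|\partial_3u\|^2+\int_0^t\|\partial_3u\|_{H^1}^2\,ds\le C\big(\|\partial_3u_0\|^2+\|f\|_{L^2(0,t;H)}^2\big)e^{C(t+\G(t))}.
\end{equation}
\end{lemm}
\begin{proof}
Since $S$ is bounded, the usual Galerkin argument \cite{Tem} and Lemma \ref{classical} give the maximal solution, whose $H^1$-norm blows up if $T^*<\infty$. By \eqref{XY},
\[
\|u\cdot\nabla u\|\le C\|u\|_X\|u\|_{H^1}^{1/2}\|u\|_{H^2}^{1/2}.
\]
Testing \eqref{abs} with $Au+u$, we find that $e:=a(u,u)+\|u\|^2$ satisfies
\[
e'\le C(1+\Omega^2+\|u\|_X^4)e+C\|f\|^2 .
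\]
This proves the blow-up criterion.

Vertical translations preserve $V$, $a$ and $b$, and commute with $S$. Hence $\partial_3u\in L^2_{\rm loc}V$ and $\partial_t\partial_3u\in L^2_{\rm loc}V'$. Since $S$ is skew-adjoint,
\[
\frac12\frac{d}{dt}\|\partial_3u\|^2+a(\partial_3u,\partial_3u)=b(\partial_3u,\partial_3u,u)-(f,\partial_3^2u).
\]
By \eqref{XY} and \eqref{b}, the trilinear term is at most $C\|u\|_X\|\partial_3u\|^{1/2}\|\partial_3u\|_{H^1}^{3/2}$. The Young and Gronwall inequalities give \eqref{vert}.
\end{proof}

We now diagonalize $S$. Put $H_\osc:=(1-E_0)H$. We use the identities
\begin{equation}\label{vec}
\curl(e_3\times u)=-\partial_3u\quad\text{if }\dv u=0,\qquad e_3\times\curl y=\nabla y_3-\partial_3y .
\end{equation}
The next lemma is essentially known (compare \cite{YG,MNBG}), but its proof is short.

\begin{lemm}\label{spec}
We have $SE_0=0$. The operator $R=\curl$ with the domain $W\cap H_\osc$ is self-adjoint on $H_\osc$. It has a compact inverse and commutes with vertical translations. On $H_\osc$ we have $S=-\partial_3R^{-1}$.
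\end{lemm}
\begin{proof}
If $u\in E_0H$, then $u_h$ is divergence-free and tangent to $\partial\Sigma$. So it has a single-valued stream function, $e_3\times u$ is a gradient, and $Su=0$.

On $H_\osc$ the operators $\partial_3^{-1}$ and $S$ are bounded, skew-adjoint and commute. Hence $G:=-\partial_3^{-1}S$ is self-adjoint, and $\curl Gw=w$ by \eqref{vec}. By Lemma \ref{classical} (3), $G$ maps $H_\osc$ boundedly into $W\cap H_\osc$. In particular $G$ is compact and injective.

Conversely, let $w\in W\cap H_\osc$. Then $\curl w\in H_\osc$, and $y:=w-G\curl w$ is curl-free. By \eqref{vec}, the field $\partial_3y\in H$ is a gradient. Thus $\partial_3y=0$, and so $y=0$. Therefore $R=G^{-1}$.
\end{proof}

Consequently, the complexification of $H$ has an orthonormal basis $\{\phi_j\}\subset W\cap H^2$ with
\[
\partial_3\phi_j=ik_j\phi_j,\quad k_j\in\mathbb{Z},\qquad \phi_j^\tau=e^{i\omega_j\tau}\phi_j ,
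\]
consisting of the following two families.
\begin{itemize}
\item If $k_j=0$, then $\omega_j=0$ and $(1+A)\phi_j=\mu_j^2\phi_j$ with $\mu_j\ge1$.
\item If $k_j\ne0$, then $\phi_j$ is smooth, $R\phi_j=\lambda_j\phi_j$ and $\omega_j=k_j/\lambda_j$. We put $\mu_j:=|\lambda_j|$. Since $\|S\|\le1$, we have $1\le|k_j|\le\mu_j$.
\end{itemize}
Define
\[
\|v\|_s^2:=\sum_j\mu_j^{2s}|(v,\phi_j)|^2 .
\]
By Lemmas \ref{classical} and \ref{spec}, $W=\{v\in H\ ;\ \|v\|_1<\infty\}$, and $\|\cdot\|_1$ is equivalent to the $H^1$-norm on $W$. For $v\in W$, the function $\tau\mapsto v^\tau$ is thus a uniform limit of trigonometric polynomials with values in $V$, and $\|v^\tau\|_1=\|v\|_1$. Hence $\bar a$ and $\bar b$ are well defined and bounded on $W$, and
\begin{equation}\label{coer}
\bar a(v,v)+\|v\|^2\ge c\|v\|_1^2,\qquad \bar b(u,v,w)=-\bar b(u,w,v).
\end{equation}

We denote by $E_\omega$ the orthogonal projection onto the modes with $\omega_j=\omega$. This agrees with the previous meaning of $E_0$. We denote by $P_N$ the projection onto the finitely many modes with $\mu_j\le N$; it preserves real fields. Let $\F_\osc$ be the space of real finite combinations of modes with $k_j\neq0$, and let $\F_\pm$ be its subspace defined by $\pm\lambda_j>0$. For $K\in\{1,2,4,\dots\}$, let $\F_\pm(K)$ be the subspace defined by $K\le\pm\lambda_j<2K$.

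\section{Linear estimates}
This section deals with the solutions $w^\tau$ of the linear equation $\partial_\tau w^\tau+Sw^\tau=0$. Its goal is the following bilinear estimate.

\begin{prop}\label{bilinear}
There exists $C=C(\Sigma)$ such that, for all $K\le L$, $w\in\F_\pm(K)$ and $y\in\F_\mp(L)$,
\[
\Big\langle\int_Q|w^\tau|^2|y^\tau|^2\,dx\Big\rangle^{1/2}\le CK^{3/4}L^{1/4}\|w\|\|y\| .
\]
\end{prop}

For $w\in\F_\pm$ we define two nonnegative functions of $(\tau,x_3)$ by
\[
\rho_w:=\int_0^\infty\|e^{-s|R|}w^\tau\|_{L^2(\Sigma)}^2\,ds,\qquad J_w:=\|(R^{-1}w^\tau)_3\|_{L^2(\Sigma)}^2 .
\]
They are trigonometric polynomials, and
\begin{equation}\label{mass}
m_w:=\int_\T\rho_w\,dx_3=\frac12\|w\|_{-1/2}^2,\qquad \int_\T J_w\,dx_3\le\|w\|_{-1}^2 .
\end{equation}

\begin{lemm}\label{law}
If $w\in\F_\pm$, then $\partial_\tau\rho_w=\pm\partial_3J_w$. If $w\in\F_+$ and $y\in\F_-$, then
\begin{equation}\label{inter}
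\Big\langle\int_\T(J_w\rho_y+\rho_wJ_y)\,dx_3\Big\rangle\le\frac1{4\pi}\Big(\|w\|_{-1}^2\|y\|_{-1/2}^2+\|w\|_{-1/2}^2\|y\|_{-1}^2\Big).
\end{equation}
\end{lemm}
\begin{proof}
Put $U:=e^{-s|R|}w^\tau$ and $q:=(R^{-1}U)_3$. By Lemma \ref{spec}, $\partial_\tau U=\partial_3R^{-1}U$. The second identity in \eqref{vec}, applied to $R^{-1}U$, then gives
\[
\partial_\tau U+e_3\times U=\nabla q .
\]
Since $U$ is divergence-free and tangent to the wall,
\[
\partial_\tau\int_\Sigma|U|^2\,dx_h=2\int_\Sigma\dv(qU)\,dx_h=\partial_3\int_\Sigma2qU_3\,dx_h .
\]
On $\F_\pm$ we have $|R|R^{-1}=\pm1$. Hence $\partial_sq=\mp U_3$, that is, $2qU_3=\mp\partial_s(q^2)$. Integration over $s\in(0,\infty)$ proves the first assertion.

Now let $w\in\F_+$ and $y\in\F_-$. Let $\Phi$ be the primitive in $x_3$ of $\rho_w-m_w/2\pi$ with zero mean on $\T$. Then $\partial_\tau\Phi=J_w-\frac1{2\pi}\int_\T J_w\,dx_3$. Using $\partial_\tau\rho_y=-\partial_3J_y$ and integrating by parts, we obtain
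\[
\frac{d}{d\tau}\int_\T\Phi\rho_y\,dx_3=\int_\T(J_w\rho_y+\rho_wJ_y)\,dx_3-\frac1{2\pi}\int_\T(m_yJ_w+m_wJ_y)\,dx_3 .
\]
The left-hand side is the derivative of a bounded function, so its mean in $\tau$ is zero. Now \eqref{inter} follows from \eqref{mass}.
\end{proof}

The flux $J_w$ involves only a vertical component. The next lemma shows that vertical components control the whole field on each horizontal section.

\begin{lemm}\label{slice}
For $w\in\F_\osc$, $K\ge1$ and every fixed $x_3$,
\[
\|w\|_{H^1(\Sigma)}\le C\sum_{m+l\le2}K^{1-m-l}\|(\partial_3^mR^lw)_3\|_{L^2(\Sigma)},
\]
where $m,l$ are nonnegative integers.
\end{lemm}
\begin{proof}
The planar field $w_h$ is tangent to $\partial\Sigma$, and
\[
\dv_hw_h=-\partial_3w_3,\qquad \curl_hw_h=(Rw)_3 .
\]
Let $\mathbf t$ be the unit tangent to a component of $\partial\Sigma$. The condition $\curl w\cdot n=0$ reads $\partial_3(w\cdot\mathbf t)=\partial_{\mathbf t}w_3$. So the circulation of $w_h$ along this component is independent of $x_3$. It vanishes because $E_0w=0$.

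A planar field with zero divergence, curl, normal component and circulations is the gradient of a harmonic function with zero Neumann data, and so it is zero. By the Rellich theorem, the last term of the planar estimate in Lemma \ref{classical} (3) can therefore be dropped:
\begin{equation}\label{wh}
\|w_h\|_{H^1(\Sigma)}\le C\big(\|\partial_3w_3\|_{L^2(\Sigma)}+\|(Rw)_3\|_{L^2(\Sigma)}\big).
\end{equation}

Next, \eqref{vec} gives $\nabla_hw_3=\partial_3w_h+(e_3\times Rw)_h$. Applying \eqref{wh} to $\partial_3w$ and $Rw$, we get
\[
\|w_3\|_{H^2(\Sigma)}\le C\|w_3\|_{L^2(\Sigma)}+C\sum_{m+l=2}\|(\partial_3^mR^lw)_3\|_{L^2(\Sigma)} .
\]
We conclude by the interpolation inequality
\[
\|w_3\|_{H^1(\Sigma)}\le CK\|w_3\|_{L^2(\Sigma)}+CK^{-1}\|w_3\|_{H^2(\Sigma)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{bilinear}]
For the moment we do not assume $K\le L$. Put
\[
\tilde w:=Rw,\qquad \tilde y:=|R|\big(1-e^{-|R|/L}\big)^{-1}y .
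\]
Then $\tilde w\in\F_\pm(K)$, $\tilde y\in\F_\mp(L)$, $\|\tilde w\|\le2K\|w\|$ and $\|\tilde y\|\le CL\|y\|$. Since $y^\tau=\int_0^{1/L}e^{-s|R|}\tilde y^\tau\,ds$, we have
\[
\|w_3^\tau\|_{L^2(\Sigma)}^2=J_{\tilde w},\qquad \|y^\tau\|_{L^2(\Sigma)}^2\le L^{-1}\rho_{\tilde y}.
\]
Hence \eqref{inter} yields
\[
\Big\langle\int_\T\|w^\tau_3\|_{L^2(\Sigma)}^2\|y^\tau\|_{L^2(\Sigma)}^2\,dx_3\Big\rangle\le C\Big(1+\frac KL\Big)\|w\|^2\|y\|^2 .
\]
The operator $\partial_3^mR^l$ commutes with $S$ and maps $\F_\pm(K)$ into itself with norm at most $(2K)^{m+l}$. We apply the last estimate to $\partial_3^mR^lw$ and use Lemma \ref{slice}. This gives, for all $K$ and $L$,
\begin{equation}\label{H1L2}
\Big\langle\int_\T\|w^\tau\|_{H^1(\Sigma)}^2\|y^\tau\|_{L^2(\Sigma)}^2\,dx_3\Big\rangle\le CK^2\Big(1+\frac KL\Big)\|w\|^2\|y\|^2 .
\end{equation}

Now let $K\le L$. By the Gagliardo--Nirenberg inequality, with all norms taken on $\Sigma$,
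\[
\big\||w^\tau||y^\tau|\big\|_{L^2}\le\|w^\tau\|_{L^{12}}\|y^\tau\|_{L^{12/5}}
\le C\big(\|w^\tau\|_{H^1}\|y^\tau\|_{L^2}\big)^{5/6}\big(\|w^\tau\|_{L^2}\|y^\tau\|_{H^1}\big)^{1/6}.
\]
We square this and use the H\"older inequality in $(\tau,x_3)$. We bound the first factor by \eqref{H1L2}, and the second by \eqref{H1L2} with $w$ and $y$ exchanged. The resulting constant is
\[
C(K^2)^{5/6}(L^3/K)^{1/6}=CK^{3/2}L^{1/2}.\qedhere
\]
\end{proof}

\section{Estimates for the resonant system}
We begin with the cancellations. They are known in the periodic case \cite{BMN1,CDGG}, and the first one goes back to Greenspan \cite{Gre}.

\begin{lemm}\label{cancel}
Let $y\in E_0V$ and $w\in\F_\osc$ be real. Then
\begin{gather*}
\bar b(w,w,y)=0,\qquad \bar b(y+w,y+w,|R|w)=\bar b(w,w,|R|w),\\
\bar a(y+w,|R|w)=\bar a(|R|^{1/2}w,|R|^{1/2}w).
\end{gather*}
\end{lemm}
\begin{proof}
The terms $\bar a(y,|R|w)$ and $\bar b(y,y,|R|w)$ vanish by integration in $x_3$.

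Write $w=\sum_\lambda w_\lambda$ with real fields $w_\lambda$ such that $Rw_\lambda=\lambda w_\lambda$. Let $\beta$ be one of the bilinear forms $a$, $b(y,\cdot,\cdot)$, $b(\cdot,y,\cdot)$, $b(\cdot,\cdot,y)$. It is invariant under vertical translations. Hence, for two modes in $H_\osc$, the mean $\langle\beta(\phi_j^\tau,\overline{\phi_l^\tau})\rangle$ vanishes unless $k_j=k_l$ and $\omega_j=\omega_l$. These two conditions force $\lambda_j=\lambda_l$. Thus
\[
\langle\beta(w_\lambda^\tau,w_{\lambda'}^\tau)\rangle=0\qquad\text{for }\lambda\ne\lambda' .
\]
This proves the assertion on $\bar a$.

For the diagonal terms of $\bar b$, put $U:=w_\lambda^\tau$. Since $\curl U=\lambda U$, we have $U\cdot\nabla U=\nabla|U|^2/2$. Therefore $b(U,U,y)=-b(U,y,U)=0$. Also $b(y,U,U)=0$ by \eqref{b}.
\end{proof}

\begin{prop}\label{tri}
For all $w\in\F_\osc$,
\[
|\bar b(w,w,|R|w)|\le C\|w\|_{1/2}\|w\|_1\|w\|_{3/2}.
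\]
\end{prop}
\begin{proof}
Write $w=w_++w_-$ with $w_\pm\in\F_\pm$, and put $\alpha_\pm:=|R|w_\pm^\tau$. Then $\curl w^\tau=\alpha_+-\alpha_-$ and $|R|w^\tau=\alpha_++\alpha_-$. Since $w^\tau\cdot\nabla w^\tau$ and $\curl w^\tau\times w^\tau$ differ by a gradient,
\begin{align*}
\bar b(w,w,|R|w)&=\Big\langle\int_Q\big((\alpha_+-\alpha_-)\times w^\tau\big)\cdot(\alpha_++\alpha_-)\,dx\Big\rangle\\
&=-2\Big\langle\int_Qw^\tau\cdot(\alpha_+\times\alpha_-)\,dx\Big\rangle .
\end{align*}

We decompose each of the three factors into pieces in the spaces $\F_\pm(K)$. Let $c_K$ be the $L^2$-norm of the part of $w$ with $K\le\mu_j<2K$. Consider one term, and let $K_1\le K_2\le K_3$ be its three frequencies in increasing order. Both helicities occur in this term. So a factor of frequency $K_1$ can be paired with another factor of the opposite helicity. We apply Proposition \ref{bilinear} to this pair and estimate the third factor in $L^2$. The two operators $|R|$ contribute at most $4K_2K_3$. Therefore
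\[
|\bar b(w,w,|R|w)|\le C\sum_{K_1\le K_2\le K_3}K_1^{3/4}K_2K_3^{5/4}c_{K_1}c_{K_2}c_{K_3}.
\]
Since $K_2c_{K_2}\le\|w\|_1$, the right-hand side is at most
\[
C\|w\|_1\sum_{K_1\le K_3}\Big(1+\log_2\frac{K_3}{K_1}\Big)\Big(\frac{K_1}{K_3}\Big)^{1/4}\big(K_1^{1/2}c_{K_1}\big)\big(K_3^{3/2}c_{K_3}\big).
\]
The Young inequality for sequences finishes the proof.
\end{proof}

Given $t_1<T$, $v_1\in W$ and $g\in L^2(t_1,T;H)$, consider the Galerkin system for $z=z_N(t)\in P_NH$:
\begin{equation}\label{Gal}
(\partial_tz,\phi)+\bar a(z,\phi)+\bar b(z,z,\phi)=(g,\phi)\quad\text{for all }\phi\in P_NH,\qquad z(t_1)=P_Nv_1 .
\end{equation}

\begin{prop}\label{Galbound}
The solution $z_N$ exists on $[t_1,T]$. Put $\eta_N(t):=\sup_{\tau\in\mathbb{R}}\|z_N(t)^\tau\|_X$. There is a constant $\Gamma$, independent of $N$, such that
\[
\sup_{[t_1,T]}\|z_N\|^2+\int_{t_1}^T\big(\|z_N\|_1^2+\eta_N^4\big)\,dt\le\Gamma .
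\]
\end{prop}
\begin{proof}
Taking $\phi=z$ and using \eqref{coer}, we bound $z$ in $L^\infty H\cap L^2W$ uniformly in $N$. In particular $z$ exists on $[t_1,T]$.

Put $w:=z-E_0z$ and take $\phi=|R|w\in P_NH$. Lemma \ref{cancel}, \eqref{coer} and Proposition \ref{tri} give
\[
\frac12\frac{d}{dt}\|w\|_{1/2}^2+c\|w\|_{3/2}^2\le\|w\|_{1/2}^2+C\|w\|_{1/2}\|w\|_1\|w\|_{3/2}+\|g\|\|w\|_{3/2}.
\]
Hence
\[
\frac{d}{dt}\|w\|_{1/2}^2+c\|w\|_{3/2}^2\le C(1+\|w\|_1^2)\|w\|_{1/2}^2+C\|g\|^2 .
\]
The integral of $\|w\|_1^2$ is already bounded. So the Gronwall inequality bounds $\sup_t\|w\|_{1/2}^2+\int\|w\|_{3/2}^2\,dt$. Finally, by \eqref{XY} and interpolation,
\[
\eta_N^4\le C\|E_0z\|_{L^4(\Sigma)}^4+C\|w\|_1^4\le C\|z\|^2\|z\|_1^2+C\|w\|_{1/2}^2\|w\|_{3/2}^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}
We first prove the result on a finite time interval.

\begin{prop}\label{finite}
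For $M,T>0$ there exist $\Omega_*$ and $B$ with the following property. If
\begin{equation}\label{data}
\|u_0\|_{H^1}+\|f\|_{L^2(0,T;H)}\le M
\end{equation}
and $|\Omega|\ge\Omega_*$, then the solution of \eqref{abs} satisfies $T^*>T$ and $\G(T)\le B$.
\end{prop}

The proof needs two lemmas on sequences of solutions. Let $|\Omega_n|\to\infty$, and let $(u_{0,n},f_n)$ satisfy \eqref{data}. Let $T_n\in(0,T]$ be smaller than the maximal existence time of the corresponding solution $u_n$. On $[T_n,T]$ we redefine $u_n$ as the solution of the linear equation obtained by omitting the nonlinear term. Then
\begin{equation}\label{energy}
\|u_n(t)\|^2+2\int_0^ta(u_n,u_n)\,ds=\|u_{0,n}\|^2+2\int_0^t(f_n,u_n)\,ds,\qquad0\le t\le T .
\end{equation}
So $u_n$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$. Put
\[
v_n:=e^{\Omega_ntS}u_n,\qquad g_n:=e^{\Omega_ntS}f_n .
\]

\begin{lemm}\label{compact}
Along a subsequence, $g_n\rightharpoonup g$ in $L^2(0,T;H)$, and there is a weakly continuous $v:[0,T]\to H$ with the following properties.
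\begin{itemize}
\item[(1)] $(v_n,\phi)\to(v,\phi)$ uniformly on $[0,T]$ for each $\phi\in H$. Moreover $v_n\to v$ in $L^2(0,T;H)$, and $v_n(t)\to v(t)$ in $H$ for $t=0$ and for a.e.\ $t$.
\item[(2)] $e^{-i\omega\Omega_nt}u_n\rightharpoonup E_\omega v$ in $L^2(0,T;V)$ for each $\omega\in\mathbb{R}$.
\item[(3)] $v\in L^2(0,T;W)$.
\item[(4)] $\lim_{t\to0}\limsup_{n\to\infty}\|u_n\|_{L^2(0,t;V)}=0$.
\end{itemize}
\end{lemm}
\begin{proof}
(1) The Coriolis term does not appear in the equation for $(v_n,\phi_j)$. Since $\phi_j\in H^2\subset L^\infty$,
\[
\Big|\frac{d}{dt}(v_n,\phi_j)\Big|\le C_j\big(\|u_n\|_{H^1}+\|u_n\|\|u_n\|_{H^1}+\|f_n\|\big),
\]
which is bounded in $L^2(0,T)$. The Ascoli--Arzel\`a theorem and a diagonal argument give the first assertion.

The embedding $V\subset H$ is compact and $P_N\to1$ strongly. Hence
\[
\|(1-P_N)v_n\|=\|(1-P_N)u_n\|\le\varepsilon_N\|u_n\|_{H^1},\qquad\varepsilon_N\to0 .
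\]
This gives the strong convergence in $L^2(0,T;H)$ and at $t=0$. A further subsequence converges for a.e.\ $t$.

(2) The sequence is bounded in $L^2(0,T;V)$, and its $j$-th coefficient is $e^{i(\omega_j-\omega)\Omega_nt}(v_n,\phi_j)$. By (1) and the Riemann--Lebesgue lemma, this converges weakly in $L^2(0,T)$ to the $j$-th coefficient of $E_\omega v$.

(3) For a finite set $I\subset\mathbb{R}$, (2) and the Riemann--Lebesgue lemma give
\[
0\le\Big\|u_n-\sum_{\omega\in I}e^{i\omega\Omega_nt}E_\omega v\Big\|_{L^2V}^2=\|u_n\|_{L^2V}^2-\sum_{\omega\in I}\|E_\omega v\|_{L^2V}^2+o(1).
\]
Hence $\sum_\omega\|E_\omega v\|_{L^2V}^2<\infty$.

For a.e.\ $t$, every $E_\omega v(t)$ belongs to $W$. This is clear for $\omega=0$. For $\omega\ne0$ it follows from $\lambda_j=k_j/\omega$, which gives
\[
\|E_\omega v\|_1=|\omega|^{-1}\|\partial_3E_\omega v\|<\infty .
\]
By the equivalence of norms on $W$,
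\[
\|v\|_1^2=\sum_\omega\|E_\omega v\|_1^2\le C\sum_\omega\|E_\omega v\|_{H^1}^2,
\]
and (3) follows.

(4) By \eqref{energy}, (1) and the weak lower semicontinuity of the norm,
\[
\limsup_{n\to\infty}\,2\int_0^ta(u_n,u_n)\,ds\le\|v(0)\|^2-\|v(t)\|^2+Ct^{1/2},
\]
where $C=C(M,T)$. Since $v$ is weakly continuous, $\liminf_{t\to0}\|v(t)\|\ge\|v(0)\|$. Now use Lemma \ref{classical} (1).
\end{proof}

We call $t_1\in(0,T)$ a \emph{good time} if $v(t_1)\in W$ and $v_n(t_1)\to v(t_1)$ in $H$. By Lemma \ref{compact}, almost every time is good.

\begin{lemm}\label{compare}
Let $t_1$ be a good time, and assume $T_n>t_1$ for large $n$. Let $z_N$ solve \eqref{Gal} with $v_1=v(t_1)$ and with the force $g$ of Lemma \ref{compact}. Put
\[
Z_{n,N}:=e^{-\Omega_ntS}z_N,\qquad r_{n,N}:=u_n-Z_{n,N}.
\]
Then
\[
\lim_{N\to\infty}\limsup_{n\to\infty}\Big(\sup_{[t_1,T_n]}\|r_{n,N}\|^2+\int_{t_1}^{T_n}\|r_{n,N}\|_{H^1}^2\,dt\Big)=0 .
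\]
\end{lemm}
\begin{proof}
We fix $N$ and write $z,Z,r$ without indices. Since $\partial_tZ+\Omega_nSZ=e^{-\Omega_ntS}\partial_tz$, we have on $[t_1,T_n]$
\begin{equation}\label{rel}
\frac12\frac{d}{dt}\|r\|^2+a(r,r)=b(r,r,Z)-F_n,
\end{equation}
where
\[
F_n:=(\partial_tz-g_n,v_n-z)+a(Z,r)+b(Z,Z,r).
\]
The function $F_n$ is defined on all of $(t_1,T)$ and is bounded in $L^2(t_1,T)$ for fixed $N$. We compute its weak limit.

By Lemma \ref{compact} (1), the first term converges weakly to $(\partial_tz-g,v-z)$.

Next, $z$ has finitely many modes. So the functional $a(z^\tau,\cdot)+b(z^\tau,z^\tau,\cdot)$ is a finite sum of terms $\psi(t)e^{-i\omega\tau}\Lambda(\cdot)$, with $\psi$ continuous and $\Lambda\in V'$. By Lemma \ref{compact} (2) and (3),
\[
e^{-i\omega\Omega_nt}\Lambda(u_n)\rightharpoonup\Lambda(E_\omega v)=\big\langle e^{-i\omega\tau}\Lambda(v^\tau)\big\rangle\qquad\text{in }L^2(t_1,T).
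\]
By the Riemann--Lebesgue lemma, the same holds with $(Z,z)$ in place of $(u_n,v)$. Therefore
\[
F_n\rightharpoonup F:=(\partial_tz-g,v-z)+\bar a(z,v-z)+\bar b(z,z,v-z)\qquad\text{in }L^2(t_1,T).
\]
In particular, $\int_{t_1}^tF_n\,ds\to\int_{t_1}^tF\,ds$ uniformly in $t$.

Put $y:=(1-P_N)v$. Using \eqref{Gal} with $\phi=P_Nv-z$, we find
\[
F=\bar a(z,y)-\bar b(z,y,z)-(g,y).
\]
By \eqref{b}, $|F|\le C(\|z\|_1+\eta_N^2+\|g\|)\|y\|_1$. Proposition \ref{Galbound} and Lemma \ref{compact} (3) now show that
\[
\delta_N:=\int_{t_1}^T|F|\,dt\to0\qquad\text{as }N\to\infty .
\]

Finally, \eqref{XY} and \eqref{b} give $|b(r,r,Z)|\le C\eta_N\|r\|^{1/2}\|r\|_{H^1}^{3/2}$. Integrating \eqref{rel}, we obtain for $t_1\le t\le T_n$
\begin{align*}
\|r(t)\|^2+c\int_{t_1}^t\|r\|_{H^1}^2\,ds\le{}&\|(1-P_N)v(t_1)\|^2+2\delta_N+o(1)\\
&+C\int_{t_1}^t(1+\eta_N^4)\|r\|^2\,ds .
\end{align*}
Here $o(1)\to0$ as $n\to\infty$, uniformly in $t$. Since $\int\eta_N^4\,dt\le\Gamma$, the Gronwall inequality proves the lemma.
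\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Suppose that the assertion fails for some $M$ and $T$. By Lemma \ref{local}, there is a sequence as above such that $\G_n(T_n)=n$, where $\G_n(t):=\int_0^t\|u_n\|_X^4\,ds$. We pass to the subsequence of Lemma \ref{compact}. By \eqref{vert} and \eqref{XY}, there is $C_1=C_1(M,T)$ such that
\begin{equation}\label{d3}
\|\partial_3u_n\|_{L^4(0,t;Y)}\le C_1e^{C_1\G_n(t)},\qquad t\le T_n .
\end{equation}

We first treat a short initial interval. Lemma \ref{aniso} with $g'=0$ gives
\[
\G_n(t)^{1/4}\le\ell^{-1/2}\|u_n\|_{L^4(0,t;Y)}+\ell^{1/2}C_1e^{C_1\G_n(t)},\qquad t\le T_n .
\]
Choose $\ell\in(0,1]$ with $\ell^{1/2}C_1e^{C_1}\le1/4$. By \eqref{XY} and Lemma \ref{compact} (4), there is $t_0\in(0,T)$ such that
\[
\ell^{-1/2}\|u_n\|_{L^4(0,t_0;Y)}\le\frac14\qquad\text{for large }n .
\]
For $t\le\min\{t_0,T_n\}$, the bound $\G_n(t)\le1$ then implies $\G_n(t)\le1/16$. By continuity, we conclude that $T_n>t_0$ and $\G_n(t_0)\le1$ for large $n$.

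Next, fix a good time $t_1\in(0,t_0)$. Let $\Gamma$ be the constant of Proposition \ref{Galbound} for the data $v(t_1)$ and the force $g$, and put
\[
B_1:=(\Gamma^{1/4}+1)^4+2 .
\]
For large $n$ there is $T_n'\in(t_0,T_n)$ with $\G_n(T_n')=B_1$. We apply Lemma \ref{aniso} to the pair $u_n$, $Z_{n,N}$ on $[t_1,T_n']$. Since $\|Z_{n,N}\|_X\le\eta_N$, it follows from \eqref{d3} that
\begin{align*}
(B_1-1)^{1/4}&\le\|u_n\|_{L^4(t_1,T_n';X)}\\
&\le\Gamma^{1/4}+\ell^{-1/2}\|r_{n,N}\|_{L^4(t_1,T_n;Y)}+\ell^{1/2}C_1e^{C_1B_1}
\end{align*}
for every $\ell\in(0,1]$. We let $n\to\infty$, then $N\to\infty$, and finally $\ell\to0$. By Lemma \ref{compare} and \eqref{XY}, we obtain $B_1-1\le\Gamma$. This contradicts the definition of $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We extend $u_0$ and $f$ to $Q$ by reflection and let $u$ be the maximal solution of \eqref{abs}. By uniqueness, $u$ has the same symmetry, so its restriction to $D$ solves \eqref{NS}. Conversely, the extension of a strong solution of \eqref{NS} is a strong solution of \eqref{abs}. This gives the uniqueness.

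A symmetric field $\xi\in V$ with $a(\xi,\xi)=0$ is a rigid motion tangent to $\partial D$, which vanishes on the side wall if $\gamma>0$. Hence such fields form exactly the space $\K$. For $\xi\in\K$ we have
\[
a(u,\xi)=0,\qquad S\xi=0,\qquad b(u,u,\xi)=0,\qquad (f,\xi)=0 .
\]
So the projection $\xi_0$ of $u(t)$ onto $\K$ is constant in time. By Lemma \ref{classical} (1) and the Rellich theorem, $a(u,u)\ge c\|u-\xi_0\|_{H^1}^2$. The energy identity then gives
\[
\frac{d}{dt}\|u-\xi_0\|^2+c\|u-\xi_0\|_{H^1}^2\le C\|f\|^2 .
\]
Thus there is $M_1=CM$, independent of $\Omega$, such that $\|u_0\|_{H^1}\le M_1$ and
\[
\|u(t)\|\le M_1,\qquad \|u\|_{L^2(t,t+1;H^1)}\le M_1,\qquad \|f\|_{L^2(t,t+2;H)}\le M_1,
\]
as long as $u$ exists.

Let $\Omega_0$ and $B$ be the constants of Proposition \ref{finite} for $(M,T)=(2M_1,2)$, and let $|\Omega|\ge\Omega_0$. Put $s_0:=0$. If $s_m<T^*$ and $\|u(s_m)\|_{H^1}\le M_1$, then
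\[
T^*>s_m+2,\qquad \int_{s_m}^{s_m+2}\|u\|_X^4\,dt\le B .
\]
We can then choose $s_{m+1}\in[s_m+1,s_m+2]$ with $\|u(s_{m+1})\|_{H^1}\le M_1$. By induction, $T^*=\infty$. The bound on $\partial_3u$ follows from \eqref{vert} on each interval $[s_m,s_m+2]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\K=\{0\}$, the energy inequality gives
\[
\int_0^t\|u\|_{H^1}^2\,ds\le C\|u_0\|^2+CM^2(t+1)\qquad\text{for all }t>0 .
\]
Hence $\|u(t_*)\|_{H^1}\le CM$ for all $t_*$ in a set of positive measure, with $C$ independent of $u_0$. We choose such a time from which the energy inequality holds, and apply Theorem \ref{thm1} to the data $u(t_*)$. The classical weak--strong uniqueness \cite{Tem} is not affected by the skew-adjoint term $\Omega Su$. So $u$ coincides with the strong solution for $t\ge t_*$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
\begin{proof}[Proof of Theorem \ref{thm2}]
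We first prove the uniqueness. If $v$ satisfies \eqref{class}, then Lemma \ref{aniso} and \eqref{XY} give
\[
\sup_\tau\|v^\tau\|_X\le\eta:=C\big(\|v\|\|v\|_1+\|\partial_3v\|\|\partial_3v\|_1\big)^{1/2}\in L^4(0,T).
\]
By \eqref{b}, a solution in this class has $\partial_tv\in L^2(0,T;W')$. Hence the difference $d=v-v'$ of two such solutions satisfies
\[
\frac12\frac{d}{dt}\|d\|^2+\bar a(d,d)=\bar b(d,d,v)\le C\eta\|d\|^{1/2}\|d\|_1^{3/2}.
\]
By \eqref{coer} and the Gronwall inequality, $d=0$.

For the existence, let $|\Omega_n|\to\infty$ and $u_n:=u^{\Omega_n}$. By Proposition \ref{finite}, we may take $T_n=T$ in Section 5 for large $n$. By \eqref{vert}, $\partial_3u_n$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$.

Let $v$ and $g$ be given by Lemma \ref{compact}. The Riemann--Lebesgue lemma shows that $g=E_0f$. Since $\partial_3\phi_j=ik_j\phi_j$, the proof of Lemma \ref{compact} (2) and (3) also applies to $\partial_3u_n$. Thus $v$ satisfies \eqref{class}.

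Let $t_1$ be a good time. We have $\|r_{n,N}\|=\|v_n-z_N\|$. So Lemma \ref{compare} and the weak lower semicontinuity of the norm show that
\[
z_N\to v\quad\text{and}\quad v_n\to v\qquad\text{in }C([t_1,T];H).
\]
Moreover, $z_N$ is bounded in $L^2(t_1,T;W)$. For a finite combination $\phi$ of modes, $\nabla\phi^\tau$ is bounded in $L^3$. Hence
\[
|\bar b(z_N,z_N,\phi)-\bar b(v,v,\phi)|\le C_\phi\|z_N-v\|\big(\|z_N\|_1+\|v\|_1\big).
\]
We can therefore pass to the limit in \eqref{Gal}. By density, $v$ satisfies the equation in \eqref{RES} on $(t_1,T)$. Since $t_1$ can be arbitrarily small, it does so on $(0,T)$.

Near $t=0$, \eqref{energy} gives
\[
\|v_n(t)-u_0\|^2\le2(u_0-v_n(t),u_0)+Ct^{1/2}.
\]
By Lemma \ref{compact} (1) and the weak continuity of $v$, the right-hand side is uniformly small for small $t$ and large $n$. By the weak lower semicontinuity, $\|v(t)-u_0\|$ is then small as well. Thus $v_n\to v$ in $C([0,T];H)$, and $v$ solves \eqref{RES}. The limit is unique, so the whole family converges as $|\Omega|\to\infty$.

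Finally, let $\phi\in E_0V$. Integration in $x_3$, Lemma \ref{cancel} and density give
\[
\bar a(v,\phi)=a(E_0v,\phi),\qquad \bar b(v,v,\phi)=b(E_0v,E_0v,\phi).
\]
Hence \eqref{RES}, tested with such $\phi$, is the weak form of the two-dimensional Navier--Stokes equations for $E_0v$.
\end{proof}

\end{document}
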